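\documentclass[11pt,reqno]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{definition}[theorem]{Definition}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\DeclareMathOperator{\conv}{conv}
\DeclareMathOperator{\cone}{cone}
\DeclareMathOperator{\Span}{span}
\DeclareMathOperator{\edges}{edges}
\DeclareMathOperator{\err}{err}
\newcommand{\R}{\mathbb{R}}
\newcommand{\E}{\mathbb{E}}
\renewcommand{\P}{\mathbb{P}}
\newcommand{\one}{\mathbf{1}}
\newcommand{\s}{\sigma}
\newcommand{\e}{\varepsilon}
\newcommand{\ip}[2]{\langle #1,#2\rangle}
\newcommand{\algo}[2]{\par\bigskip\textsc{#1}\par\nopagebreak\smallskip
  \noindent\fbox{\parbox{0.96\textwidth}{#2}}\par\bigskip}

\begin{document}

\title[Smoothed complexity of the shadow-vertex method]{Walks on random polytopes:
the smoothed complexity of the shadow-vertex method up to logarithmic factors}
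\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Consider a linear program with $n$ constraints and $d$ variables whose data
are perturbed by Gaussian noise of standard deviation $\s$. Vershynin showed
that the simplex method solves it in an expected number of pivot steps that is
polylogarithmic in $n$. The best bound so far, due to Bach and Huiberts, is
$O(d^{11/4}\s^{-1/2}\log^{7/4}n+d^3\log^2n)$.

We improve this to $O^*(d^{5/4}\s^{-1/2}+d^{3/2})$, where logarithmic factors
are suppressed. We also show that, up to such factors, the shadow-vertex walk
can be this long on programs with polynomially many constraints. So all the
exponents are optimal for this method.

The same approach applies to sections of randomly perturbed polytopes by a
fixed plane. The optimal exponent of $1/\s$ in their size, which was known to
lie between $1/2$ and $3/2$, turns out to be $1$.
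\end{abstract}

\maketitle
\setcounter{tocdepth}{1}
\tableofcontents

\section{Introduction}

Spielman and Teng \cite{ST} proposed to explain the practical speed of the
simplex method by its behavior on slightly perturbed inputs. The input is a
linear program
\begin{equation*}\tag{LP}
\begin{aligned}
 &\text{maximize } \ip zx\\
 &\text{subject to } Ax\le b,
\end{aligned}
\end{equation*}
with $z\ne0$ and with an $n\times d$ matrix $A$ whose rows are $a_1,\dots,a_n$.
In a {\em smoothed linear program}, the vectors $(a_i,b_i)$ are obtained from
arbitrary centers $(\bar a_i,\bar b_i)$ of norm at most $1$ by adding
independent $N(0,\s^2)$ noise to all coordinates.

The pivot rule in this theory is the shadow-vertex rule of Gass and Saaty
\cite{GS}. Given a vertex that is optimal for an initial objective $z_0$, it
moves the objective along the segment from $z_0$ to $z$ and follows the optimal
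vertex. Spielman and Teng bounded the expected number of pivot steps by a
polynomial in $n$, $d$ and $1/\s$. Vershynin made the dependence on $n$
polylogarithmic.

\begin{theorem}\cite{V}\label{old}
A two-phase shadow-vertex simplex method solves a smoothed linear program with
$d>3$ variables and $n>d$ constraints in an expected number of
$O(\log^7n\,(d^9+d^3\s^{-4}))$ pivot steps.
\end{theorem}

For small $\s$, this was improved to $O(d^2\s^{-2}\sqrt{\log n})$ by Dadush and
Huiberts \cite{DH}, and to $O(d^{13/4}\s^{-3/2}\log^{5/4}n)$ by Huiberts, Lee
and Zhang \cite{HLZ}. Bach and Huiberts \cite{BH} then used a random initial
objective to obtain
\begin{equation}\label{BH}
 O\big(d^{11/4}\s^{-1/2}\log^{7/4}n+d^3\log^2n\big).
\end{equation}
They also proved that every pivot rule may need
$\Omega(d^{1/2}\s^{-1/2}\log^{-1/4}(4/\s))$ steps when
$n=\lfloor(4/\s)^d\rfloor$. This settles the exponent of $\s$, but it leaves a
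wide gap in the dimension. Even the second term of \eqref{BH} is far from
Borgwardt's average-case value $d^{3/2}\sqrt{\log n}$, obtained for
$n\to\infty$ \cite{B}.

We close this gap for the shadow-vertex method. Throughout the paper,
$$
 \ell:=\log\big((2+\s^{-1})\,d\log n\big).
$$

\begin{theorem}[Main]\label{main}
For all $n>d\ge2$ and $\s>0$, a two-phase shadow-vertex simplex method solves
a smoothed linear program in an expected number of
$$
 O\big((d^{5/4}\s^{-1/2}+d^{3/2})\,\ell\sqrt{\log n}\,\big)
$$
pivot steps.
\end{theorem}

\noindent Theorem~\ref{precise} gives a sharper dependence on $n$.
The method never makes more than $2n^{3d}$ steps, so $\ell$ may be replaced by
$\min(\ell,d\log n)$. Hence the bound improves on \eqref{BH} for all values of
the parameters.

The exponents $5/4$, $1/2$ and $3/2$ cannot be lowered, whatever the
distribution of the initial objective.

\begin{theorem}[Lower bound]\label{lower}
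Let $d\ge C$ and $\s\le c/\sqrt{\log d}$, and let the initial objective
$z_0\ne0$ have any distribution and be independent of the noise. There is a
smoothed linear program with $n\le Cd\s^{-1/2}$ constraints for which the
expected number of vertices that maximize some objective in $[z_0,z]$ is at
least
$$
 c\big(d^{5/4}\s^{-1/2}\log^{-1/2}(1/\s)+d^{3/2}\big).
$$
Here $C,c>0$ are absolute constants.
\end{theorem}

All these vertices are visited by the walk from $z_0$ to $z$. So {\em the
smoothed complexity of the shadow-vertex method is $d^{5/4}\s^{-1/2}+d^{3/2}$,
up to logarithmic factors}. We do not determine the exact powers of the
logarithms. Also, Theorem~\ref{lower} says nothing about other pivot rules,
which might have a better dependence on $d$.

\section{Outline of the approach}

\subsection{Counting: long edges and large heights}

As in \cite{BH}, the initial objective is a Gaussian vector $g$. The walk is
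then no longer than the number of vertices of the {\em shadow}, the projection
of the feasible set onto $\Span(z,g)$. Random objectives appeared earlier in
\cite{KS,DHa}.

Suppose a pivot step follows an edge $e$ and makes the constraint $j$ tight.
Before the step, the slack of this constraint was $h\|e\|$, where the
{\em height} $h$ is the distance from $a_j$ to the span of the constraint
vectors that are tight on $e$. If the slack is not small, then either the edge
is long or the height is large. Long edges are few because the shadow is
convex. This is a variant of the dichotomy between long edges and large angles
in \cite{HLZ}, and we measure lengths relative to the norm of the vertex as in
\cite{BH}.

The gain comes from sharp estimates of the other two quantities. The heights
are summed all at once, by a Gaussian integration by parts on the normal cones.
(Crossings of the normal fan were related to its surface area in \cite{DHa}.)
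The relative slack is shown to be typically at least $c\s/(d\sqrt{\log n})$,
by passing to the subset of constraints with the largest expected shadow.

\subsection{Phase-I: adding a vertex}

A random objective can be unbounded on a program that has a solution. Also,
poorly conditioned artificial constraints would cost powers of $d$. We combine
the idea of adding a vertex \cite{V} with the classical big-$M$ method. One set
of $d+1$ artificial constraints both bounds the feasible set and provides a
starting vertex. These constraints carry as much noise as the real ones.

\subsection{Sections of randomly perturbed polytopes}

The analyses in \cite{ST,V,DH,HLZ} go through sections of a random polytope by
a {\em fixed} plane. Huiberts, Lee and Zhang showed that the exponent of $1/\s$
in their size is between $1/2$ and $3/2$. Their experiments suggested that it
is at least $3/4$. We find its value.

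\begin{theorem}[Sections of random polytopes]\label{sections}
Let $a_1,\dots,a_n$, $n>d\ge3$, be independent Gaussian vectors in $\R^d$ with
standard deviation $\s$ and with centers of norm at most $1$. Let $E$ be a
two-dimensional subspace, and let $P=\conv(a_1,\dots,a_n)$.

(i) One has
$\E|\edges(P\cap E)|\le Cd^{7/4}(\s^{-1}+\sqrt d\,)\sqrt\ell\,\log^{5/4}n$.

(ii) If $\s\le c\,d^{-5}2^{-d}$ and $n=2d-2$, then the centers and $E$ can be
chosen so that $\E|\edges(P\cap E)|\ge2^{d-2}$.
\end{theorem}

For the largest admissible $d$, part (ii) gives $c\s^{-1}\log^{-5}(1/\s)$
edges with $n,d=O(\log(1/\s))$. Thus no bound on fixed sections can yield
Theorem~\ref{main}.

\section{Preliminaries}

\subsection{Notation}

We write $C,c,C_1,\dots$ for positive absolute constants; $C$ and $c$ may
change from line to line. The rows indexed by a set $I$ form $A_I$ and $b_I$,
and $\cone(a_I)$ is the convex cone generated by $(a_i)_{i\in I}$. The standard
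normal density and distribution function are $\phi$ and $\Phi$, and $\gamma$
is the standard Gaussian density on $\R^d$. We use the classical inequality
\begin{equation}\label{mills}
 \phi(t)/\Phi(t)\le1+\max(-t,0),\qquad t\in\R.
\end{equation}
For a $k\times l$ standard Gaussian matrix with $k\ge l$, with probability at
least $1-2e^{-t^2/2}$,
\begin{equation}\label{sv}
 \text{all singular values lie in }[\sqrt k-\sqrt l-t,\ \sqrt k+\sqrt l+t];
\end{equation}
see \cite[Theorem II.13]{DS}.

\subsection{Gaussian systems}

It is convenient to scale the noise to $1$.

\begin{definition}
Let $d\ge2$, $n\ge3$ and $\Lambda\ge2$. A {\em Gaussian system} is a system
$Ax\le b$ with $n$ independent rows $a_i\sim N(\bar a_i,I_d)$,
$\|\bar a_i\|\le\Lambda$, and with a right hand side of one of two types:

{\rm(G)} the $b_i\sim N(\bar b_i,1)$ are independent of each other and of $A$,
and $|\bar b_i|\le\Lambda$;

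{\rm(U)} the $b_i\in\{-1,0,1\}$ are deterministic.
\end{definition}

Put $\rho(x)=(1+\|x\|^2)^{1/2}$ in case (G) and $\rho(x)=\|x\|$ in case (U).
This is the standard deviation of the slack $b_i-\ip{a_i}x$. With $g$ standard
Gaussian, we also put
$$
 K:=\log(\Lambda d\log n),\qquad
 w:=\frac1d\,\E\max_{|I|\le d}\sum_{i\in I}\ip{\bar a_i}g .
$$
We call $w$ the {\em width} of the system. By the Cauchy--Schwarz inequality
and the bound on the maximum of $n$ normal variables,
\begin{equation}\label{width}
 w\le C\Lambda\sqrt{\min(d,\log n)}.
\end{equation}

\subsection{Vertices, walls and shadows}

For a $d$-set $I$ with $b_I\ne0$, let $x_I=A_I^{-1}b_I$. We call $I$ a
{\em vertex} if $Ax_I\le b$. So the origin, which can be a degenerate vertex in
case (U), is never counted. Almost surely, no constraint outside $I$ is tight
at $x_I$. The objectives maximized at a vertex $I$ form $\cone(a_I)$, and these
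cones have disjoint interiors.

A {\em flag} is a pair $(I,j)$ where $I$ is a vertex and $j\in I$. It has a
{\em wall} $F=\cone(a_{I\setminus\{j\}})$, a unit normal $\nu$ to this wall,
and a {\em height} $h=|\ip{a_j}\nu|$. We suppress the dependence of $F,\nu,h$
on the flag. Integrals over $F$ are with respect to $(d-1)$-dimensional
Lebesgue measure.

Let $E$ be an oriented two-dimensional subspace that is independent of the
system, and let $\pi$ be the orthogonal projection onto $E$. A vertex $I$ is a
{\em shadow vertex} if $\cone(a_I)\cap E\ne\{0\}$. Almost surely, this
intersection is then an angle whose two sides lie in the relative interiors of
walls, and $E$ is transversal to all walls. The counterclockwise side is the
{\em exit ray} of $I$. When the objective rotates in $E$, the shadow-vertex
method visits only shadow vertices, apart from possibly the origin, and each of
them at most once.

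\section{Solving linear programs: Adding a vertex in Phase-I}

The algorithm is given $\s$ as a parameter. It first divides all constraints
by $\s$, so we assume in this section and the next that the noise has variance
$1$ and that the centers have norm at most $\s^{-1}$.

Let $D=d+1$. We write points of $\R^D$ as $(x,t)$, and $e_D=(0,1)$. Fix an
orthonormal basis $q_1,\dots,q_D$ of $\R^D$ with $\sum_jq_j=\sqrt D\,e_D$. Put
$$
 L=C_1\sqrt{D\log D},\quad B_0=\s^{-1}+C_2\sqrt{d\log n},\quad
 B=\max\big(B_0,\ \max_i\|a_i\|+C_1\sqrt{\log n}\,\big),
$$
where $C_1$ is large and $C_2$ is large in terms of $C_1$.

\algo{Adding a Vertex}{
Draw independently $v_j\sim N(Lq_j,I_D)$ for $j\le D$ and $\beta_i\sim N(B,1)$
for $i\le n$. Repeat until:
\begin{enumerate}
\item[(a)] $e_D$ lies in the interior of $\cone(v_1,\dots,v_D)$;
\item[(b)] the point $(x^0,t^0)$ with $\ip{v_j}{(x^0,t^0)}=1$ for all $j$
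 satisfies $\|x^0\|<t^0$;
\item[(c)] $\beta_i>\|a_i\|$ for all $i$.
\end{enumerate}}

\begin{lemma}\label{adding}
For every input, each trial succeeds with probability at least $1/2$.
\end{lemma}

\begin{proof} See Appendix~\ref{a:adding}. \end{proof}

Let $u_j\in\R^d$ consist of the first $d$ coordinates of $v_j$. For a large
number $M$, consider the polyhedron
$$
 Q=\{(x,t):\ \ip{a_i}x-\beta_it\le b_i\ \ (i\le n),\quad
              \ip{v_j}{(x,t)}\le M\ \ (j\le D)\}
$$
and its section at $t=0$,
$$
 P_M=\{x:\ Ax\le b,\quad\ip{u_j}x\le M\ \ (j\le D)\}.
$$
We call the last $D$ constraints {\em artificial} and the others {\em real}.
No value of $M$ has to be chosen. The quantities that are compared in a pivot
step are affine functions of $M$, and we compare them as $M\to\infty$. Almost
surely, $Q$ and $P_M$ are simple for all large $M$.

\algo{Solver for (LP)}{
Run \textsc{Adding a Vertex}, and draw $g\sim N(0,I_d)$.
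\begin{description}
\item[Phase-I] Start at $M(x^0,t^0)$ and apply the shadow-vertex method on $Q$,
 rotating the objective from $e_D$ through $(g,0)$ to $-e_D$. Stop when an edge
 crosses $t=0$. If none does, report that (LP) is infeasible.
\item[Phase-II] Start at the crossing point and apply the shadow-vertex method
 on $P_M$, from the objective $g$ to $z$. If the final basis has an artificial
 constraint, report that (LP) is unbounded. Otherwise return the final vertex.
\end{description}}

\begin{proposition}
\textsc{Solver for (LP)} is almost surely correct.
\end{proposition}

\begin{proof}
By (b) and (c), $M(x^0,t^0)$ is a vertex of $Q$ for large $M$, and by (a) it
maximizes $t$. Condition (a) also shows that the $u_j$ positively span $\R^d$.
Hence $Q\cap\{t\ge0\}$ is bounded. So Phase-I either crosses $t=0$ or ends at a
minimizer of $t$ with $t>0$. In the second case $P_M$ is empty for all large
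$M$, and (LP) is infeasible.

Every point of the walk maximizes $\ip gx$ among the points of $Q$ with the
same $t$. So the crossing point is a vertex of $P_M$ that is optimal for $g$,
and Phase-II finds the vertex of $P_M$ that is optimal for $z$. If (LP) is
bounded, its solution is almost surely unique, and for large $M$ it is this
vertex, with a real basis. Conversely, a real optimal basis of $P_M$ is optimal
for (LP).
\end{proof}

\section{Bounding the complexity via shadows of Gaussian systems}

We now prove Theorem~\ref{main} in the following form.

\begin{theorem}\label{precise}
The expected number of pivot steps of \textsc{Solver for (LP)} is at most
$$
 C\ell\Big(d^{5/4}\s^{-1/2}\min(d,\log n)^{1/4}\log^{1/4}n
            +d^{3/2}\log^{1/2}n\Big).
$$
\end{theorem}

It follows from a geometric estimate, which is proved in
Section~\ref{s:shadows}.

\begin{theorem}[Shadows of Gaussian systems]\label{shadow}
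Let $E=\Span(z,g)$, where $z\neq0$ is fixed and $g$ is a standard Gaussian
vector independent of a Gaussian system. Then the expected number of shadow
vertices is at most
$$
 CK\,d^{5/4}\log^{1/4}n\,\big(w+\sqrt{d\log n}\,\big)^{1/2}.
$$
\end{theorem}

\begin{proof}[Proof of Theorem~\ref{precise}]
The solver never makes more than $\binom{n+D}D+\binom{n+D}d\le2n^{3d}$ steps.
By Gaussian concentration, $\P\{B\ne B_0\}\le n^{-3d}$, so this event
contributes at most $2$. By Lemma~\ref{adding}, conditioning on (a)--(c) at
most doubles the expectation of a nonnegative variable. So it suffices to count
the shadow vertices of $Q$ and of $P_M$ when $B=B_0$ and the $v_j,\beta_i$ are
not conditioned. The plane in Phase-I is $\Span(e_D,(g,0))$. It does not change
if we give $(g,0)$ an independent normal last coordinate. Thus the planes in
both phases have the form required by Theorem~\ref{shadow}.

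Consider a basis that is feasible for all large $M$. If it is real, it is a
vertex of the system of real constraints, which is of type (G). If it has an
artificial constraint, divide all inequalities by $M$ and let $M\to\infty$. We
see that it is a vertex of the system with right hand side $0$ in the real
constraints and $1$ in the artificial ones. That system is of type (U). Whether
the cone of a basis meets $E$ does not depend on the right hand side.

So we need four applications of Theorem~\ref{shadow}, in dimension $d$ or
$d+1$ and with at most $2n$ constraints. In each of them
$\Lambda\le C(\s^{-1}+\sqrt{d\log n})$, and so $K\le C\ell$. The centers
$\bar a_i$ contribute at most $C\s^{-1}\sqrt{\min(d,\log n)}$ to the width, as
in \eqref{width}. The common last coordinate $-B_0$ contributes at most $B_0$.
The artificial centers contribute at most $2L$, since there are $D$ of them and
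they have norm at most $L$. Therefore
$$
 w\le C\big(\s^{-1}\sqrt{\min(d,\log n)}+\sqrt{d\log n}\,\big),
$$
and the theorem follows.
\end{proof}

\section{Shadows of Gaussian systems}\label{s:shadows}

Fix a Gaussian system. Until Section~\ref{s:walls}, $E$ is any random plane
independent of the system, with two {\em marked lines} through the origin and
an orthonormal basis $u_1,u_2$. For $S\subseteq\{1,\dots,n\}$, let $N(S)$ be
the expected number of shadow vertices of the subsystem formed by the
constraints in $S$.

\subsection{Slack in an extremal subsystem}

Put $s=c_1/(d\sqrt{\log n})$ with a small constant $c_1$. A vertex $I$ of the
subsystem $S$ is {\em crowded} if $b_j-\ip{a_j}{x_I}<s\rho(x_I)$ for some
$j\in S\setminus I$.

\begin{lemma}[Slack]\label{slack}
Suppose $S$ maximizes $N(S)$. Then the expected number of crowded shadow
vertices of $S$ is at most $N(S)/4$.
\end{lemma}

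\begin{proof}
We start with the double counting behind the sampling lemma of G\"artner and
Welzl \cite{GW}. Consider the pairs $(I,j)$ such that $j\in S$ and $I$ is a
shadow vertex of $S\setminus\{j\}$. Their expected number is
$\sum_jN(S\setminus\{j\})\le|S|\,N(S)$. The pairs in which $x_I$ satisfies
constraint $j$ account for exactly $(|S|-d)N(S)$ of this. So the expected
number of pairs in which $x_I$ violates constraint $j$ is at most $dN(S)$.

Fix $I$ and $j$, and condition on everything except $(a_j,b_j)$. Then
$X=(b_j-\ip{a_j}{x_I})/\rho(x_I)$ has distribution $N(\mu,1)$ for some $\mu$.
We claim that
\begin{equation}\label{onedim}
 \P\{0\le X<s\}\le Cs\sqrt{\log n}\;\P\{X<0\}+\frac sn\,\P\{X\ge0\}.
\end{equation}
If $\mu\le s+\sqrt{2\log n}$, then \eqref{mills} gives
$\Phi(s-\mu)\le e^{Cs\sqrt{\log n}}\,\Phi(-\mu)$, so the first term suffices.
Otherwise the left side is at most $s\phi(\mu-s)\le s/(n\sqrt{2\pi})$, and the
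second term suffices.

Summing \eqref{onedim} over the pairs, we bound the expected number of crowded
shadow vertices by $(Csd\sqrt{\log n}+s)N(S)\le N(S)/4$.
\end{proof}

\subsection{Removing the extreme scales}

Expected numbers of vertices are insensitive to small moves of the centers.
Put $\delta=c_2/(d\log^{3/2}n)$ with a small constant $c_2$.

\begin{lemma}[Stability]\label{stability}
Fix $b\in\R^n$ and Borel sets $\mathcal B_I\subseteq\R^{d\times d}$. Let
$f(\bar A)$ be the expected number of vertices $I$ with $A_I\in\mathcal B_I$
when the rows $a_i\sim N(\bar a_i,I_d)$ are independent. If
$\|\bar a_i-\bar a_i'\|\le\delta$ for all $i$, then
$f(\bar A)\le2f(\bar A')+1$. The same holds for every subsystem.
\end{lemma}

\begin{proof} See Appendix~\ref{a:stability}. \end{proof}

Choose $\Lambda'=\Lambda+C\sqrt{d\log n}$ so that
$\P\{\max_i|b_i|>\Lambda'\}\le n^{-d}$, and put
$$
 \eta=\frac{\delta}{128\Lambda},\qquad R=\frac{64\Lambda'}\delta .
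$$
Both $\log(1/\eta)$ and $\log R$ are at most $CK$. A shadow vertex $I$ is
{\em extreme} if its exit ray makes an angle less than $\eta$ with a marked
line, or if $\max_l|\ip{u_l}{x_I}|>R$.

\begin{lemma}\label{cutoff}
For every $S$, the expected number of extreme shadow vertices of $S$ is at most
$N(S)/4+9$.
\end{lemma}

\begin{proof}
The event $\max_i|b_i|>\Lambda'$ contributes at most $1$. Condition on $E$ and
on a vector $b$ outside this event. Let $N'$ be the conditional expectation of
the number of shadow vertices. The extreme ones fall into eight classes: four
arcs for the exit ray, and four inequalities $\ip u{x_I}>R$ with
$u\in\{\pm u_1,\pm u_2\}$.

For each class $\mathcal C_0$ we define pairwise disjoint classes
$\mathcal C_0,\dots,\mathcal C_{63}$ of shadow vertices, with membership
depending only on $A_I$. For each $k<64$ we also give a transformation of the
rows that preserves the law of the noise, moves the centers by at most
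$\delta$, and sends $\mathcal C_0$ into $\mathcal C_k$.

If $\mathcal C_0$ is defined by an open arc of length $2\eta$, let
$\mathcal C_k$ be defined by this arc rotated by $2k\eta$. Apply to all $a_i$
the same rotation of $E$, extended by the identity on $E^\perp$.

If $\mathcal C_0$ is defined by $\ip u{x_I}>R$, let $\mathcal C_k$ be defined
by $k/R<1/\ip u{x_I}<(k+1)/R$. Apply the shear $a_i\mapsto a_i+tb_iu$ with
$t=k/R$. For a vertex in $\mathcal C_0$, the shear divides $x_I$ and all the
slacks by the positive number $1+t\ip u{x_I}$. So $I$ remains a vertex, and
$1/\ip u{x_I}$ increases by $t$. Since $u\in E$, the cone of $I$ still meets
$E$.

In both cases Lemma~\ref{stability} gives
$\E|\mathcal C_0|\le2\,\E|\mathcal C_k|+1$ for every $k$. Averaging over $k$
yields $\E|\mathcal C_0|\le N'/32+1$. It remains to add up the eight classes.
\end{proof}

\subsection{Counting argument}

Let $H$ be the maximum, over all subsystems, of
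$$
 \E\sum\frac h{\|\pi\nu\|}.
$$
The sum runs over the flags whose wall meets $E$ in a ray at angle at least
$\eta$ from both marked lines.

\begin{proposition}\label{counting}
The expected number of shadow vertices of the whole system is at most
$C\big(K+(KHd\sqrt{\log n}\,)^{1/2}\big)$.
\end{proposition}

\begin{proof}
It suffices to bound $N(S)$ for the subsystem $S$ that maximizes it. Let $P$ be
its feasible set. The objectives on the exit ray of a shadow vertex $I$ are
maximized on an edge of $P$ that issues from $x_I$. Different shadow vertices
give edges that project onto different edges of the convex polygon $\pi(P)$.
At most two of these edges are unbounded, and at most two end at the origin.
Discard the corresponding vertices, and also the crowded and the extreme ones.
By Lemmas~\ref{slack} and \ref{cutoff}, the remaining family $\mathcal G$
satisfies $\E|\mathcal G|\ge N(S)/2-13$.

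The edge of $I\in\mathcal G$ ends at a vertex $I'$, which has one index
$j\notin I$. Put $e=x_{I'}-x_I$ and $\rho=\rho(x_I)$. The wall of the flag
$(I',j)$ contains the exit ray of $I$. Hence these flags are distinct, and all
of them occur in the sum that defines $H$. The vector $e$ is parallel to the
normal $\nu$ of $(I',j)$, so
$$
 \frac h{\|\pi\nu\|}\,\|\pi e\|=\ip{a_j}e=b_j-\ip{a_j}{x_I}\ge s\rho .
$$
Consequently, for every $\kappa\in(0,1]$,
\begin{equation}\label{dichotomy}
 1\le\frac1\kappa\min\Big(1,\frac{\|\pi e\|}\rho\Big)
     +\frac\kappa s\cdot\frac h{\|\pi\nu\|}.
\end{equation}

We sum the first term one coordinate at a time. Let $u\in\{u_1,u_2\}$ and
$r=(1+\max_i\|a_i\|)^{-1}$. For both types of systems $\rho\ge r$, so
$\rho_0:=\max(r,|\ip u{x_I}|)\le\min(\rho,R)$. Let $J$ be the interval with
endpoints $\ip u{x_I}$ and $\ip u{x_{I'}}$. On its initial part of length
$\min(|J|,\rho_0)$ we have $|t|\le2\rho_0$. Hence
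$$
 \min\Big(1,\frac{|\ip ue|}\rho\Big)\le3\int_{J\cap[-2R,2R]}\frac{dt}{r+|t|}.
$$
Since $\pi(P)$ is convex, almost every $t$ lies in at most two of the intervals
$J$. So, using Jensen's inequality,
$$
 \E\sum_{\mathcal G}\min\Big(1,\frac{\|\pi e\|}\rho\Big)
 \le C\,\E\log(1+2R/r)\le CK .
$$
Now \eqref{dichotomy} gives $\E|\mathcal G|\le CK/\kappa+\kappa H/s$. Choose
$\kappa=\min(1,\sqrt{Ks/H})$.
\end{proof}

\subsection{Summing the heights}\label{s:walls}

\begin{lemma}[Heights]\label{heights}
Let $y(t)$, $t_0<t<t_1$, be a smooth random curve that is independent of the
system. Suppose $y(t)\sim N(m(t),\e(t)^2I_d)$, where $\e(t)$ is bounded away
from zero and $t_0,t_1$ are finite. Then, for every subsystem,
$$
 \E\sum\frac h{|\ip{y'(t)}\nu|}
 \le Cd\big(w+\sqrt{d\log n}\,\big)\int_{t_0}^{t_1}\frac{dt}{\e(t)}.
$$
The sum runs over all flags and all times $t$ at which the curve crosses the
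relative interior of the wall transversally.
\end{lemma}

\begin{proof}
Condition on the system, and let $p_t$ be the density of $y(t)$. Near a
crossing of a wall $F$, the curve spends time $(2+o(1))\zeta/|\ip{y'(t)}\nu|$
in the slab $F+[-\zeta,\zeta]\nu$ as $\zeta\to0$. By Fatou's lemma, the flag
contributes at most $\int_{t_0}^{t_1}\big(h\int_Fp_t\big)\,dt$.

For the flag $(I,j)$ we have $\cone(a_I)=F+\R_+a_j$, and this parametrization
has Jacobian $h$. Integrating along the rays parallel to $a_j$, we obtain
$$
 h\int_Fp_t=-\int_{\cone(a_I)}\ip{a_j}{\nabla p_t}
 =\frac1{\e(t)}\,\E_g\Big[\ip{a_j}g\,\one\{m(t)+\e(t)g\in\cone(a_I)\}\Big],
$$
where $g$ is standard Gaussian. The cones have disjoint interiors. So the sum
over all flags is at most
$$
 \frac1{\e(t)}\,\E_g\max_{|I|\le d}\sum_{j\in I}\ip{a_j}g .
$$
Now average over the system. The centers contribute $dw$ to the expected
maximum. The noise contributes at most
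$d\,\E\max_j|\ip{a_j-\bar a_j}g|\le Cd\sqrt{d\log n}$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{shadow}]
Assume $\|z\|=1$, and mark the lines $\R z$ and $\R g$. The sum that defines
$H$ depends on $g$ only through its direction. So, at the cost of a constant
factor, we may restrict the expectation to the event
$\sqrt d/2\le\|g\|\le2\sqrt d$.

By the law of sines, a ray of $E$ at angle at least $\eta$ from both marked
lines contains a point $\pm z\pm tg$ with $\sin\eta\le t\|g\|\le1/\sin\eta$.
Also, $\|\pi\nu\|\ge|\ip g\nu|/\|g\|$. Apply Lemma~\ref{heights} to the four
curves $y(t)=\pm z\pm tg$, with $\e(t)=t$ and
$c\eta/\sqrt d<t<C/(\eta\sqrt d)$. This gives
$$
 H\le C\sqrt d\cdot d\big(w+\sqrt{d\log n}\,\big)K .
$$
Proposition~\ref{counting} completes the proof.
\end{proof}

\section{Sections of random polytopes by a fixed plane}

\subsection{Proof of Theorem~\ref{sections}(i)}

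Scale the noise to $1$, and take $\Lambda=2+\s^{-1}$. Almost surely, the facets
of $P$ are simplices whose hyperplanes miss the origin. Every edge of $P\cap E$
lies in its own facet $\conv(a_i)_{i\in I}$. Such an $I$ is a shadow vertex of
$Ax\le\one$ or of $Ax\le-\one$. So it suffices to count the shadow vertices of
a system of type (U).

Let $z_1,z_2$ be an orthonormal basis of $E$, and let
$\tau=c\delta/(\Lambda\sqrt d)$. Consider the random plane
$E'=\Span(z_1+\tau g_1,\,z_2+\tau g_2)$, where $g_1,g_2$ are independent
standard Gaussian vectors conditioned to have norm at most $2\sqrt d$. There is
an orthogonal map $U$ with $UE=E'$ and
$\|U-I_d\|\le C\tau\sqrt d\le\delta/\Lambda$. Applying $U$ to the rows moves
the centers by at most $\delta$. So by Lemma~\ref{stability}, the expected
number of shadow vertices for $E$ is at most one plus twice that for $E'$.

Mark any two lines of $E'$. The curve
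$$
 y(t)=(z_1+\tau g_1)\cos t+(z_2+\tau g_2)\sin t,\qquad 0<t<2\pi,
$$
meets all rays of $E'$ but one, and it has $y'(t)\in E'$ and $\|y'(t)\|\le2$.
Removing the conditioning on $g_1,g_2$ costs a constant factor, and then
Lemma~\ref{heights} applies with $\e(t)=\tau$. With \eqref{width} we obtain
$$
 H\le Cd\sqrt{\log n}\,(\Lambda+\sqrt d\,)/\tau
   \le Cd^{5/2}(\Lambda+\sqrt d\,)^2\log^2n .
$$
Now apply Proposition~\ref{counting}. \qed

\subsection{Proof of Theorem~\ref{sections}(ii)}

We use repeated folding, as do the constructions in \cite{BN,HLZ}. The point
is to keep both the slacks and the multipliers at least $2^{-d}$.

Let $k=d-1$, and let $e_0,\dots,e_k$ be the standard basis of $\R^d$. Consider
the system
\begin{equation}\label{fold}
 \ip{r_i^\pm}y\le2^{-i},\qquad r_i^\pm=\pm e_{i-1}-e_i,\qquad i=1,\dots,k,
\end{equation}
and the plane $E=\Span(e_0,v)$, where $v=-\sum_{i\ge1}2^{-i}e_i$. For each
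choice of signs $\theta_1,\dots,\theta_k$ we solve two bidiagonal $k\times k$
linear systems.

The first system is $\ip{r_i^{\theta_i}}y=2^{-i}$ with $y_k=0$. It reads
$y_{i-1}=\theta_i(2^{-i}+y_i)$, so $|y_i|\le2^{-i}-2^{-k}$ by induction. The
slack of the opposite constraint $r_i^{-\theta_i}$ is
$2(2^{-i}+y_i)\ge2^{1-k}$.

The second system is $\sum_i\mu_ir_i^{\theta_i}\in v+\R e_0$. It reads
$\mu_k=2^{-k}$ and $\mu_i=2^{-i}+\theta_{i+1}\mu_{i+1}$ for $i<k$. So
$2^{-k}\le\mu_i\le2^{1-i}-2^{-k}$.

Both solutions have norm at most $2$. The inverses of both matrices have
entries bounded by $1$, hence norm at most $k$. Suppose each vector $r_i^\pm$
and each right hand side in \eqref{fold} is perturbed by at most
$\e=c\,k^{-3/2}2^{-k}$. Then the solutions and the slacks change by at most
$Ck^{3/2}\e$. So, for all choices of signs, the opposite constraints stay
strictly satisfied and the $\mu_i$ stay positive.

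At the point $y^0=(0,1,\dots,k)$, the constraints \eqref{fold} have slacks
$\kappa_i^\pm\in[1,2k]$. Take the centers $r_i^\pm/(2\kappa_i^\pm)$, whose
norms are less than $1$. After the noise is added,
$2\kappa_i^\pm a_i^\pm=r_i^\pm+\Delta_i^\pm$. With probability at least $1/2$,
all $\|\Delta_i^\pm\|\le Ck^{3/2}\s$. For $x=2(y-y^0)$, the inequality
$\ip{a_i^\pm}x\le1$ becomes
$$
 \ip{r_i^\pm+\Delta_i^\pm}y\le2^{-i}+\ip{\Delta_i^\pm}{y^0}.
$$
This is a perturbation of \eqref{fold} of size at most $Ck^3\s\le\e$.

The first linear system now shows that $\conv(a_i^{\theta_i})_{i\le k}$ is a
face of $P$. The second shows that $E$ meets this face in exactly one point,
which lies in its relative interior. These points are $2^k$ distinct vertices
of $P\cap E$. \qed

\section{Long walks: proof of the lower bound}

We choose the centers and the objective at random, and we fix them at the end.
The walk does not change if we rescale the constraints or the variables. For a
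flag, put $\omega=\int_F\gamma$. We will show that $\sum h\omega$ is large over
certain flags whose heights are typically small, so that $\sum\omega$ is larger
still.

With a small constant $c_3$, let
$$
 T=\big\lfloor c_3\big(\s\sqrt d\,\log(1/\s)\big)^{-1/2}\big\rfloor .
$$
It suffices to prove the lower bound $cd^{3/2}\max(T,1)$. We assume $T\ge8$
until Section~\ref{s:large}.

\subsection{An intersection of polygonal cylinders}

Let $m=\lceil3d/4\rceil$ and $n=mT$. Let $u_k,v_k$, $k\le m$, be independent
standard Gaussian vectors in $\R^d$. The constraints come in $m$ {\em blocks},
with centers
$$
 \bar a_{k,l}=u_k\cos\frac{2\pi l}T+v_k\sin\frac{2\pi l}T,\qquad
 \bar b_{k,l}=1,\qquad l\in\mathbb Z/T\mathbb Z .
$$
The rows $(k,l)$ and $(k,l+1)$ are called {\em adjacent}. With probability at
least $1-n^{-d}$, all centers have norm at most $C_0\sqrt{d\log n}$. We
therefore add noise of standard deviation $\tau=\s C_0\sqrt{d\log n}$. Since
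$T\ge8$, we have $d\le\s^{-2}$ and $\log n\le C\log(1/\s)$. Thus
$$
 \zeta:=\tau\sqrt{\log n}\le Cc_3^2\,T^{-2}.
$$

By \eqref{sv} and a union bound, the following hold together with probability
at least $1/2$.
\begin{enumerate}
\item[(E1)] The $2m\times d$ matrix with rows $u_k,v_k$ has all singular values
 in $[0.1\sqrt d,\,3\sqrt d\,]$.
\item[(E2)] Any $d$ rows of the $n\times(d+1)$ noise matrix form a matrix of
 norm at most $C\zeta\sqrt d$.
\item[(E3)] $|b_i-1|\le C\zeta$ for all $i$.
\end{enumerate}

Call a flag $(I,j)$ {\em paired} if $\|x_I\|\ge0.05$ and $I$ contains exactly
one other row $j'$ from the block of $j$, which is adjacent to $j$.

\begin{lemma}\label{pairs}
Assume {\rm(E1)--(E3)}. Then the feasible set is a nonempty polytope in the
ball of radius $C$, and every vertex has at least $2d/5$ paired flags.
\end{lemma}

\begin{proof}
The origin is feasible by (E3). For a point $x$, write
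$\ip{\bar a_{k,l}}x=r_k\cos(2\pi l/T-\theta_k)$ with $r_k\ge0$. By (E1), the
vector $r=(r_k)$ satisfies $0.1\sqrt d\,\|x\|\le\|r\|\le3\sqrt d\,\|x\|$.
Constraint $i$ reads $\ip{\bar a_i}x+\err_i\le1$. By (E2), any $d$ of the
errors $\err_i$ form a vector of norm at most $C\zeta\sqrt d\,(1+\|x\|)$.

Let $x$ be feasible. In each block, the row whose angle is nearest to
$\theta_k$ gives $r_k/2\le1+|\err_i|$. Hence
$0.1\sqrt d\,\|x\|\le2\sqrt d+C\zeta\sqrt d\,(1+\|x\|)$, and so $\|x\|\le C$.

Now let $x$ be a vertex. Call row $i$ {\em noisy} if $|\err_i|>T^{-2}$, and
{\em quiet} otherwise. If $c_3$ is small, at most $d/100$ rows are noisy.
Suppose block $k$ has a quiet tight row. Then $r_k\ge1/2$. Split the block into
two halves according to the side of $\theta_k$ on which $2\pi l/T$ lies. As we
move away from $\theta_k$ in either half, the values $\ip{\bar a_{k,l}}x$ drop
at each step by at least $2r_k\sin^2(\pi/T)\ge4T^{-2}$. So each half has at
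most one quiet tight row. If the block has no noisy rows, a tight row must be
the first one in its half, since otherwise the first one would be violated.
Two tight rows in such a block are therefore adjacent.

The blocks with noisy rows contain at most $3d/100$ tight rows. There are $d$
tight rows in total. So at least $d-m-3d/100\ge d/5$ blocks contain exactly two
tight rows, which are adjacent and quiet. These blocks have $r_k\ge1/2$, whence
$\|x\|\ge\sqrt{d/5}/(6\sqrt d)\ge0.05$.
\end{proof}

\subsection{The total height is large}

\begin{lemma}\label{total}
Assume {\rm(E1)--(E3)}. Then $\sum h\omega\ge cd^{3/2}$, where the sum is over
the paired flags.
\end{lemma}

\begin{proof}
Consider an objective $y$ with $\|y\|\le2\sqrt d$. Let $I$ be the optimal
vertex, and write $y=\sum_{j\in I}\lambda_ja_j$ with $\lambda_j\ge0$. Then
$\sum_j\lambda_jb_j=\ip y{x_I}\le C\sqrt d$, so $\sum_j\lambda_j\le C\sqrt d$.
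The paired indices include at most two from each block. So (E1) and (E2) give
$\sum\ip{a_j}y^2\le Cd^2$ over these indices, and also $\|a_j\|\le C\sqrt d$.
By Markov's inequality, at least $d/5$ paired indices satisfy
\begin{equation}\label{typical}
 \lambda_j\le C/\sqrt d\quad\text{and}\quad|\ip{a_j}y|\le C\sqrt d .
\end{equation}
For such an index, $\gamma(y)\le C\gamma(y-\lambda_ja_j)$, and $y-\lambda_ja_j$
lies in the wall of $(I,j)$. So the set of $y\in\cone(a_I)$ that satisfy
\eqref{typical} has Gaussian measure at most $Cd^{-1/2}h\omega$. Summed over
the paired flags, these measures are at least
$(d/5)\,\P\{\|g\|\le2\sqrt d\}\ge d/10$.
\end{proof}

\subsection{Individual heights are small}

\begin{lemma}\label{small}
Condition on a vector $b$ that satisfies {\rm(E3)}. Fix a $d$-set $I$ and
$j\in I$, and let $\chi$ be the indicator of the event that $(I,j)$ is a paired
flag. Then $\E[h\omega\chi]\le(C/T)\,\E[\omega\chi]$, where the expectation is
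over $A$, including its centers.
\end{lemma}

\begin{proof}
We may assume that $J=I\setminus\{j\}$ contains exactly one row $j'$ from the
block of $j$, and that it is adjacent to $j$. The columns of $A$ are
independent, identically distributed, centered Gaussian vectors. Condition on
$A_J$. This fixes $\omega$, $\nu$ and the line $\{x:A_Jx=b_J\}$. We write this
line as $x(t)=x^0+t\nu$ with $x^0\perp\nu$.

The columns of $A$ remain independent and Gaussian, with a common covariance
matrix $\Sigma$. Different blocks are independent, so $a_j$ has conditional
mean $\varrho a_{j'}$, where $\varrho=\cos(2\pi/T)/(1+\tau^2)$. Moreover,
$\Sigma_{jj}$ is at most the unconditional variance of a coordinate of
$a_j-a_{j'}$, which is at most $C/T^2$.

Let $X=\ip{a_j}\nu$ and $Y(t)=Ax(t)$, so that $h=|X|$. The point $x_I$ is
$x(t)$ for the root $t$ of $Y_j(t)=b_j$. We change variables from
$\ip{a_j}{x^0}$ to this root, with Jacobian $|X|$. For $p=0,1$ this gives
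\begin{equation}\label{rice}
 \E[h^p\chi]=\int_{\|x(t)\|\ge0.05}
 \E\big[\,|X|^{p+1}\,\one\{Y(t)\le b\}\ \big|\ Y_j(t)=b_j\big]\,f_t(b_j)\,dt,
\end{equation}
where $f_t$ is the density of $Y_j(t)$.

The vectors $Ax^0$ and $A\nu$ are independent, with covariances
$\|x^0\|^2\Sigma$ and $\Sigma$. Hence $X-t\|x(t)\|^{-2}Y_j(t)$ is independent
of the whole vector $Y(t)$. Also $\E X=0$ and $\E Y_j(t)=\varrho b_{j'}$. So,
given any value of $Y(t)$ with $Y_j(t)=b_j$, the variable $X$ is normal with
variance at most $\Sigma_{jj}$ and with mean
$t\|x(t)\|^{-2}(b_j-\varrho b_{j'})$. On the domain of integration, this mean
is at most $20|b_j-\varrho b_{j'}|\le C/T^2$ in absolute value.

Every normal variable satisfies $(\E X^2)^{1/2}\le C\,\E|X|$. Therefore
$\E X^2\le(C/T)\,\E|X|$ under this conditioning. Insert this into \eqref{rice},
multiply by $\omega$, and average over $A_J$.
\end{proof}

\subsection{Counting the crossings}\label{s:crossings}

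By Lemmas~\ref{total} and \ref{small}, $\E\sum\omega\ge cd^{3/2}T$, where the
sum is over all flags.

Let $z$ be an independent standard Gaussian vector. The law of $(A,b)$ is
invariant under a common rotation of the rows of $A$. So the expected length of
the walk is the same as if $z_0$ were also standard Gaussian. In that case the
walk follows $y(t)=z_0\cos t+z\sin t$, $0\le t\le\pi/2$, and $y(t)$ and $y'(t)$
are independent standard Gaussian vectors. By the Kac--Rice formula (see
\cite[Chapter 6]{AW}), the curve crosses a given wall with probability
$(\pi/2)\,\E|\ip{y'}\nu|\cdot\omega=\sqrt{\pi/2}\,\omega$.

If the wall of $(I,j)$ is crossed, then $I$ is visited. Each visited vertex
accounts for at most two such flags. So the expected number of visited vertices
is at least $cd^{3/2}T$.

There are at most $n^d$ vertices, so the event that some center has norm
greater than $C_0\sqrt{d\log n}$ contributes at most $1$. Hence we can fix $z$
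and centers outside this event for which the bound persists, with a smaller
$c$. Dividing the constraints by $C_0\sqrt{d\log n}$ gives the required
smoothed program.

\subsection{Large noise}\label{s:large}

Suppose now that $T<8$. Take $n=\lceil Cd\rceil$ constraints with
$\bar a_i=0$ and $\bar b_i=1$. After rescaling $x$, the matrix $A$ is standard
Gaussian and $b_i\sim N(1,\s^2)$. We replace (E1)--(E3) by the event that
$$
 \|A\|\le3\sqrt n,\qquad \tfrac12\le b_i\le\tfrac32\ \text{ for all }i,\qquad
 \max_i\ip{a_i}x\ge0.1\|x\|\ \text{ for all }x .
$$
This event has probability at least $1/2$. The first condition follows from
\eqref{sv}, and the second from $\s\le c/\sqrt{\log d}$. For the third, the
average of the numbers $\max(\ip{a_i}x,0)$ exceeds $0.3$ with probability
$1-e^{-cn}$ for a fixed unit vector $x$. Under the first condition this average
is $3$-Lipschitz in $x$, and a union bound over a $0.05$-net of the sphere
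applies.

On this event the feasible set is a nonempty polytope, and all its vertices
satisfy $c_4\le\|x_I\|\le C$. Now call a flag paired whenever
$\|x_I\|\ge c_4$. The proof of Lemma~\ref{total} applies unchanged, with
$\|A\|\le C\sqrt d$ in place of (E1) and (E2). The proof of Lemma~\ref{small}
applies with $\varrho=0$, $\Sigma_{jj}=1$ and $c_4$ in place of $0.05$, and it
gives $\E[h\omega\chi]\le C\,\E[\omega\chi]$. Section~\ref{s:crossings} then
yields $cd^{3/2}$ visited vertices. This completes the proof of
Theorem~\ref{lower}. \qed

\appendix

\section{Proof of Lemma~\ref{adding}}\label{a:adding}

Condition (c) holds with probability at least $0.99$, by the choice of $B$.

For (a) and (b) we use coordinates in the basis $(q_j)$. Then
$\sqrt D\,e_D=\one$, and the matrix with rows $v_j$ is $L(I_D+X)$, where $LX$
is standard Gaussian. By \eqref{sv}, with probability at least $0.99$ we have
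$\|X\|\le5\sqrt D/L\le0.1$. In this case $\|(I_D+X)^{-1}-I_D\|\le2\|X\|$. So
the point $L(x^0,t^0)=(I_D+X)^{-1}\one$ is within distance $0.2\sqrt D$ of
$\sqrt D\,e_D$, which gives (b).

Condition (a) says that $(I_D+X^{\mathsf T})^{-1}\one=\one+\Delta$ has positive
coordinates. On the event above, $\|\Delta\|\le10D/L$. Conjugating $X$ by an
orthogonal map that fixes $\one$ preserves the law of $X$ and applies this map
to $\Delta$. So the projection of $\Delta$ onto $\one^\perp$ has a uniformly
distributed direction. The projection onto $\R\one$ has coordinates at most
$\|\Delta\|/\sqrt D$ in absolute value. By concentration on the sphere,
$\|\Delta\|_\infty\le C\sqrt{\log D/D}\,\|\Delta\|$ with probability at least
$0.99$. When both events hold, $\|\Delta\|_\infty\le10C/C_1<1$. \qed

\section{Proof of Lemma~\ref{stability}}\label{a:stability}

We first check that, for all real $\mu$,
\begin{equation}\label{hazard}
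 \frac{\phi(\mu)}{\Phi(\mu)}\le C\sqrt{\log n}\,\log\frac1{\Phi(\mu)}+\frac1n .
\end{equation}
For $\mu<0$, use \eqref{mills} and $\Phi(\mu)\le\frac12e^{-\mu^2/2}$. For
$0\le\mu\le\sqrt{2\log n}$, inequality \eqref{mills} at $-\mu$ bounds the left
side by $2(1+\mu)(1-\Phi(\mu))\le2(1+\mu)\log(1/\Phi(\mu))$. For larger $\mu$,
the left side is at most $2\phi(\mu)\le1/n$.

Write $\bar a_i'=\bar a_i+\delta v_i$ with $\|v_i\|\le1$. Fix $I$ with
$b_I\ne0$. Let $p(t)$ be the probability that $I$ is a vertex and
$A_I\in\mathcal B_I$ when the centers are $\bar a_i+tv_i$. Conditioning on
$A_I$, we have $p=\E W$, where
$$
 W=\one\{A_I\in\mathcal B_I\}\prod_{j\notin I}\Phi(\mu_j),\qquad
 \mu_j=\frac{b_j-\ip{\bar a_j+tv_j}{x_I}}{\|x_I\|}.
$$
Differentiating in $t$ gives $p'=\E[WZ]+\E[\partial_tW]$. Here
$Z=\sum_{i\in I}\ip{a_i-\bar a_i-tv_i}{v_i}$ is a centered normal variable with
variance at most $d$.

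Since $0\le W\le1$, Jensen's inequality gives
$\exp(\lambda\,\E[WZ]/p)\le e^{\lambda^2d/2}/p$ for all real $\lambda$. Hence
$|\E[WZ]|\le p\sqrt{2d\log(1/p)}$. Next, $|\partial_t\mu_j|\le1$, so
\eqref{hazard} gives $|\partial_tW|\le C\sqrt{\log n}\,W\log(1/W)+W$. By
concavity, $\E[W\log(1/W)]\le p\log(1/p)$.

Altogether, $|p'|\le Cd\log^{3/2}n\cdot p$ as long as $p\ge n^{-d}/2$. If $c_2$
is small, then $p(0)\ge n^{-d}$ implies $p(\delta)\ge p(0)/2$. So in all cases
$p(0)\le2p(\delta)+n^{-d}$. Summing over $I$ completes the proof. \qed

\end{document}
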